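\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cur}[1]{[\![#1]\!]}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\begin{document}

TITLE: Area-Minimizing Surfaces with Piecewise Smooth Boundary.
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

ABSTRACT: We show that every area-minimizing integral current in $\R^3$ bounded by a piecewise smooth Jordan curve without cusps is a compact embedded surface of finite genus. In particular this holds for all simple closed polygons. There is no assumption on the size of the angles, on convexity, or on total curvature. Cusps must be excluded: we construct a Jordan curve, smooth up to a single cusp and of total curvature less than $4\pi+\epsilon$, all of whose area-minimizing currents have infinite genus.

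\section{Introduction}

This paper determines how far the finite genus theorem of Hardt and Simon \cite{HS79} extends to piecewise smooth contours. A Jordan curve $\Gamma\subset\R^3$ is \emph{piecewise smooth} if it is a finite union of regular arcs, each $C^\infty$ up to its endpoints. Where two arcs meet, let $\omega\in[0,\pi]$ be the angle between the two tangent rays issuing from that point. The point is a \emph{corner} if $0<\omega<\pi$ and a \emph{cusp} if $\omega=0$.

We first recall what is known. An area-minimizing integral current $T$ with $\partial T=\cur\Gamma$ is a smooth embedded surface away from $\Gamma$. Fleming \cite{Fl56} gave a rectifiable $\Gamma$ for which handles accumulate at a boundary point. Hardt and Simon proved that this cannot happen if $\Gamma$ is $C^{1,\alpha}$. Their theory has been extended to boundaries with multiplicity \cite{W83} and, in part, to tangentially immersed boundaries \cite{R16}. All of this work requires $\Gamma$ to have a tangent line. Corners have long been studied for parametrized minimal disks (see \cite{Dz81},\cite{DJ11}), but there the topology is prescribed. To our knowledge, finiteness of the genus of $T$ has been open even for polygons.

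Our main result is the following.

{\bf Theorem \ref{global}:} \emph{If $\Gamma$ is a piecewise smooth Jordan curve without cusps, then every area-minimizing integral current with boundary $\cur\Gamma$ is a compact embedded surface-with-boundary, with multiplicity one. In particular it has finite genus.}

It follows from a local description.

{\bf Theorem \ref{local}:} \emph{Near a corner of angle $\omega$, the support of an area-minimizing current is either a smooth minimal surface containing $\Gamma$, or a topological half-disk whose normal is continuous at the corner. In the second case the interior angle is $\omega$, $2\pi-\omega$ or $2\pi+\omega$. The last value is possible only if $\omega<2\pi/3$.}

The hypothesis on cusps cannot be dropped.

{\bf Theorem \ref{cusp}:} \emph{For each $\epsilon>0$ there is a Jordan curve of total curvature less than $4\pi+\epsilon$, smooth up to a single cusp, all of whose area-minimizing currents have infinite genus.}

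With the same bound on total curvature, Almgren and Thurston \cite{AT77} obtained smooth unknots whose minimizers have arbitrarily large finite genus.

\subsection{Corners}

The tangent cone at a corner is a planar sector plus a multiple of the plane containing it. A Hopf-type lemma shows that at most one distinct sheet lies over the reflex sector. The difficult case has one sheet over the reflex sector and two over the convex one. At a smooth boundary point the two would have to coincide. At a corner they need not, since Hopf's lemma fails in a convex sector.

The outer sheet may then continue across an edge into either inner sheet, and the choice can switch along the edge. Half of Enneper's surface, which is area-minimizing \cite{W96}, shows such a switch. We must prove that switches do not accumulate at the corner.

We measure the height of $T$ over an almost minimal graph containing $\Gamma$. The gap between the inner sheets bounds the order of vanishing of this height by $\pi/\omega$, and below that order nothing obstructs the construction of the graph. Blow-ups of the height turn out to be homogeneous. A comparison argument then shows that their outer sheet cannot vanish along an edge, which rules out switches. The angles $\pi/2,\pi/3,\ldots$ are resonant and need a separate argument.

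Harmonic blow-up at the boundary goes back to \cite{HS79}. The frequency function is Almgren's \cite{Alm00}; for its use with different numbers of sheets on the two sides of a smooth boundary, see \cite{DDHM23}. The three-annulus argument follows Simon \cite{S85}.

\subsection{Cusps}

At a cusp the gap has no polynomial lower bound. We take a disk with a very thin ribbon attached, and let the ribbon pierce the minimizing sheet infinitely often. Each piercing creates a handle. It also moves the sheet, so the ribbon must be built inductively.

\subsection{Future Work}

We do not decide for which $\omega<2\pi/3$ the angle $2\pi+\omega$ actually occurs. Vertices where more than two arcs meet, and corners in higher dimensions, are not treated.

\subsection{Outline}

In \S2 we fix notation and state the results we quote. Tangent cones are studied in \S3 and blow-ups in \S4. Theorems \ref{local} and \ref{global} are proved in \S5, and Theorem \ref{cusp} in \S6. The appendix contains the Hopf-type lemma.

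\section{Notation}

\begin{itemize}
\item We write $x=(x',x_3)$ and identify $\R^2$ with $\R^2\times\{0\}$. Polar coordinates in $\R^2$ are $(r,\theta)$. Open disks are $D_\rho(z)$, with $D_\rho=D_\rho(0)$.
\item For currents we follow \cite{F69},\cite{S83}. The mass is $\M$, the mass measure of $S$ is $\mu_S$, and $\nu=(\nu',\nu_3)$ is the orienting unit normal. ``Minimizing'' means area-minimizing. If $T=T_1+T_2$ is minimizing and $\mu_T=\mu_{T_1}+\mu_{T_2}$, then $T_1$ is minimizing.
\item The excess of $S$ over $A\subset\R^2$ is $\e(S,A)=\int_{A\times\R}(1-\nu_3)\,d\mu_S$.
\item $\cM f=\dv\big(Df/\sqrt{1+|Df|^2}\big)$.
\end{itemize}

We use two standard results on minimizing 2-currents in $\R^3$.

\begin{itemize}
\item[(R)] Away from $\spt\partial T$, the support of $T$ is a smooth embedded minimal surface with locally constant multiplicity \cite[\S37]{S83}. Suppose $\partial T=\cur\Gamma$ near $x\in\Gamma$, with $\Gamma$ of class $C^{1,\alpha}$. By \cite{HS79}, one of the following holds near $x$. Either $T$ is a multiplicity one $C^1$ surface with boundary $\Gamma$, smooth if $\Gamma$ is. Or $\spt T$ is a smooth oriented minimal surface containing $\Gamma$, and the multiplicities on the two sides are consecutive positive integers. We call $x$ \emph{one-sided} or \emph{two-sided} accordingly. Both conditions are open on $\Gamma$.

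\item[(C)] Let $T_j$ be minimizing with locally bounded mass. Suppose the $\partial T_j$ are images of a fixed, possibly empty, piecewise smooth curve under diffeomorphisms converging smoothly to the identity. Then a subsequence converges to a minimizing current, and the mass measures and supports converge. Near an interior point of multiplicity $k$ of the limit, $T_j$ is a sum of $k$ ordered graphs which converge smoothly \cite[\S34, \S37]{S83}. Near a smooth one-sided point, $T_j$ is a single graph converging in $C^1$ up to the boundary \cite{All75}.
\end{itemize}

\section{Tangent Cones at a Corner}

In \S3--\S5, $T$ is minimizing near $0$ and $\partial T=\cur\Gamma$, where $\Gamma$ has a corner of angle $\omega$ at $0$. We take the tangent rays to be $L=\{\theta=0\}\cup\{\theta=\omega\}\subset\R^2$, and call the two open rays \emph{edges}. Put
$$\Sigma=\{0<\theta<\omega\},\qquad \Sigma'=\{\omega<\theta<2\pi\},\qquad \mu=\pi/\omega,\qquad m=\lceil\mu\rceil\ge2 .$$

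We first discard multiplicities, by a device also used in \cite{R16}. Let $T^\circ$ be the multiplicity one current with the support and orientation of $T$.

\begin{lemma}\label{multone}
Near $0$, either $\spt T$ is a smooth minimal surface without boundary, or both arcs of $\Gamma\setminus\{0\}$ are one-sided and $T^\circ$ is minimizing with $\partial T^\circ=\cur\Gamma$.
\end{lemma}

{\bf Proof:} The masses of $T^\circ$ and $T-T^\circ$ add, so $T^\circ$ is minimizing. By (R), each arc is entirely one-sided or entirely two-sided. Away from $0$, the boundary $\partial T^\circ$ is the sum of the one-sided arcs. This holds across $0$ as well, because a flat 1-chain supported at a point vanishes. Since $\partial\partial T^\circ=0$, both arcs are one-sided or neither is. If neither is, interior regularity applies to $T^\circ$. $\square$

Until Theorem \ref{local} we assume the second alternative and replace $T$ by $T^\circ$.

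\begin{lemma}\label{cone}
$T$ has a unique tangent cone at $0$. Up to the sign of $T$, it is $k\cur\Sigma+k'\cur{\Sigma'}$, oriented by $e_3$, where $(k,k')$ is $(1,0)$, $(0,1)$ or $(2,1)$.
\end{lemma}

{\bf Proof:} The component of $x\in\Gamma$ normal to $\Gamma$ is $O(|x|^2)$. So the boundary term in the monotonicity formula at $0$ is integrable, and minimizing tangent cones exist as in \cite{B77}. By (R), the link of such a cone is a disjoint union of great circles and of geodesic arcs joining the two points of $L\cap S^2$. Thus it is a circle through both points, or an arc, or an arc together with a disjoint circle.

In the last case the sum of a plane $\Pi$ and a sector meeting $\Pi$ only at $0$ would be minimizing. Translate $\Pi$ a unit distance towards the sector. The two now cross transversally, so by interior regularity some area $c>0$ can be saved in a fixed ball. Now use instead the graph over $\Pi$ of a compactly supported function $\chi$ equal to $1$ on a large disk. This costs at most $\frac12\int|D\chi|^2$, which is less than $c$ for a logarithmic cutoff. So this case does not occur.

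By the constancy theorem the cone is $\pm(\cur\Sigma+i\cur{\R^2})$ with $i\in\Z$ and a fixed sign. The density determines $i$, so the cone is unique. It has the stated form with $k,k'\ge0$ and $|k-k'|=1$.

By (C), over any closed subsector of $\Sigma$ or $\Sigma'$ and near $0$, the current $T$ consists of $k$ or $k'$ minimal graphs with $|u|/r+|Du|+r|D^2u|\to0$. They are disjoint, because $T$ has multiplicity one. Since $\Sigma'$ has opening greater than $\pi$, Lemma \ref{hopf} gives $k'\le1$. $\square$

If $(k,k')$ is $(1,0)$ or $(0,1)$, then (C) shows that $\spt T$ is a single graph whose slope tends to zero at $0$. \emph{From now on we assume $(k,k')=(2,1)$.} We work in a ball so small that $|x_3|\le|x'|$ on $\spt T$.

Choose a smooth local diffeomorphism $\psi$ of $\R^2$, with $\psi(0)=0$ and $D\psi(0)=I$, taking $L$ to the projection of $\Gamma$. Let $\mathcal Q_i$ be the space of homogeneous polynomials of degree $i$ vanishing on $L$.

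\begin{lemma}\label{center}
There is a smooth $f=O(r^2)$ whose graph contains $\Gamma$ near $0$, such that
$$\cM f=p_0+O(r^{m-1}).$$
Here $p_0$ is a homogeneous polynomial of degree $m-2$, and either $p_0=0$ or $p_0\notin\Delta\mathcal Q_m$.
\end{lemma}

{\bf Proof:} The projected arcs are transversal, so some smooth $f=O(r^2)$ has $\Gamma$ in its graph. Adding $Q\circ\psi^{-1}$ with $Q\in\mathcal Q_i$, $i\ge2$, preserves this property and changes $\cM f$ by $\Delta Q+O(r^{i-1})$. For $i<m$ we have $0<i\omega<\pi$, so $\Delta$ is injective on $\mathcal Q_i$. As $\dim\mathcal Q_i=i-1$, it maps onto the homogeneous polynomials of degree $i-2$. We correct $f$ for $i=2,\ldots,m-1$, and also for $i=m$ if possible. $\square$

Introduce coordinates $(z,y)$ by $x=(\psi(z),\,y+f(\psi(z)))$. In them $\Gamma=L\times\{0\}$. Set
$$h(r)=\sup_{\spt T\cap\{|z|<r\}}|y|,\qquad I(r)=r^{-2}\int_{\{|z|<r\}}y^2\,d\mu_T .$$
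Then $h(r)=o(r)$. By Lemma \ref{hopf}, for each $\gamma>\mu$,
\begin{equation}\label{gap}
\text{the two sheets over }\{\omega/3<\theta<2\omega/3\}\text{ differ by at least }c_\gamma r^\gamma .
\end{equation}

If $\mu=m$, let $P=r^m\sin m\theta$, which spans the harmonic polynomials in $\mathcal Q_m$. Otherwise let $P=0$. The graph of $f_t=f+tP\circ\psi^{-1}$ contains $\Gamma$, and direct computation gives
\begin{equation}\label{ft}
\cM f_t=p_0+O(r^{m-4/3})\qquad\text{whenever } |t|\le Cr^{-1/3}.
\end{equation}

\section{Blow-Ups of the Height}

\begin{definition}\label{adm}
Let $0<R\le\infty$. A sequence $(r_j,t_j,h_j)$ is \emph{admissible in $D_R$} if
$$r_j\to0,\quad h_j/r_j\to0,\quad |t_j|\le r_j^{-1/3},\quad h_j\ge\max\{r_j^{m+1/2},\|p_0\|r_j^m\},$$
and if for each $\rho<R$ and all large $j$ we have $|y-t_jP(z)|\le C_\rho h_j$ on $\spt T\cap\{|z|<\rho r_j\}$.
\end{definition}

Given such a sequence, let $S_j$ be the image of $T$ under $(z,y)\mapsto(z,y-t_jP(z))/r_j$, and put $E=E_j=h_j/r_j$. The boundary of $S_j$ is carried by $L\times\{0\}$, its height is locally $O(E)$, and it converges to the tangent cone. By the constancy theorem it projects to $2\cur\Sigma+\cur{\Sigma'}$.

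\begin{theorem}\label{blowup}
Along a subsequence, $-r_j^mh_j^{-1}p_0$ converges to a polynomial $p$, and there are functions $w$ on $\Sigma'\cap D_R$ and $v_0\le v_1$ on $\Sigma\cap D_R$ with the following properties. They solve $\Delta v=p$ and are continuous up to the edges. On each $D_\rho$, $\rho<R$, they are bounded and have finite energy. Moreover:
\begin{enumerate}
\item[(a)] Over $D_R\setminus\{0\}$, the sets $\{(z,y/E):(z,y)\in\spt S_j\}$ converge locally in Hausdorff distance to the union of the three closed graphs. On the edges, $v_0=\min(w,0)$ and $v_1=\max(w,0)$.
\item[(b)] Let $w(z_0)\ne0$ at a point $z_0$ of an edge. Over a disk about $z_0$ and for large $j$, $S_j$ is the sum of a graph over the disk and a graph over the half-disk in $\Sigma$, with slopes tending to zero. The function $w$ and the $v_i$ with $v_i(z_0)=w(z_0)$ form a solution of $\Delta v=p$ across the edge.
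\item[(c)] If $w=0$ on a segment of an edge, then $v_0=v_1$, and $w,v_0$ form a single solution $U$ of $\Delta U=p$ in $D_R$ with $U=0$ on $L$.
\item[(d)] Write $V=(w,v_0,v_1)$, with $|V|^2=w^2$ on $\Sigma'$ and $|V|^2=v_0^2+v_1^2$ on $\Sigma$. Put $J(\rho)=\rho^{-2}\int_{D_\rho}|V|^2$. If $p=0$ and $V\neq0$, then $\log J$ is convex in $\log\rho$. If in addition $J=c\rho^{2\gamma}$ on an interval, then $V$ is homogeneous of degree $\gamma$.
\end{enumerate}
\end{theorem}

{\bf Proof:} All estimates are local in $D_R$ and hold for large $j$.

\emph{Step 1: the comparison inequality.} The rescaling of $T$ by $1/r_j$ is the image of $S_j$ under a map $\Psi_j$. These maps commute with vertical translations and converge smoothly to the identity. Let $N_j$ be the upward unit normal of $\Psi_j(\R^2)$, extended to be independent of $x_3$. Write area as $\int(1-N_j\cdot\nu)+\int N_j\cdot\nu$.

The first integrand is $\frac12|\nu-N_j|^2$, and it pulls back to $(1+o(1))(1-\nu_3)$. The second term is the integral of a 2-form whose exterior derivative pulls back to $\phi_j(z)\,dz_1dz_2dy$. By \eqref{ft} and admissibility, $\phi_j/E\to p$ locally uniformly along a subsequence. So if $S'-S_j$ is a compactly supported cycle lying over a compact set $A$, then
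\begin{equation}\label{comp}
(1-o(1))\,\e(S_j,A)\le(1+o(1))\,\e(S',A)+(S'-S_j)(\phi_j\,y\,dz_1dz_2).
\end{equation}
Likewise, a graph $y=u(z)$ contained in $S_j$ is critical for $\int F_j(z,Du)+\phi_ju$. Here $F_j(z,q)$ vanishes to second order at $q=0$ and converges smoothly to $\sqrt{1+|q|^2}-1$. Thus
\begin{equation}\label{pde}
\dv(\mathcal A\,Du)=\phi_j,\qquad \mathcal A=\int_0^1D_q^2F_j(z,sDu)\,ds .
\end{equation}

\emph{Step 2: $\e(S_j,D_\rho)\le C_\rho E^2$.} Let $\chi$ be a cutoff equal to $1$ on $D_\sigma$ and supported in $D_\tau$. Push $S_j$ forward by $(z,y)\mapsto(z,(1-\chi)y)$. Over $D_\sigma$ the result is the projection of $S_j$, which has no excess. Elsewhere $\nu$ is transformed into the vector
$$n=((1-\chi)\nu'+\nu_3b,\ \nu_3),\qquad b=yD\chi,$$
and
\begin{equation}\label{n}
|n|-n_3\le1-\nu_3+|\nu'||b|+|b|^2 .
\end{equation}
So \eqref{comp} gives $\e(S_j,D_\sigma)\le C\e(S_j,D_\tau\setminus D_\sigma)+CE^2(\tau-\sigma)^{-2}$. Hole filling and the usual iteration over radii give the claim.

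\emph{Step 3: decay at the edges.} Let $z_0$ lie in a compact part of an edge. We claim that, for some $\alpha\in(0,1)$ and $\sigma_0>0$,
\begin{equation}\label{morrey}
\e(S_j,D_\sigma(z_0))\le CE^2\sigma^{2\alpha}\qquad(E\le\sigma\le\sigma_0).
\end{equation}
Let $X$ be the excess over $D_{2\sigma}(z_0)\setminus D_\sigma(z_0)$, and let $\vartheta$ be the angle about $z_0$. For some $\tau\in(\sigma,2\sigma)$, the slice $Y$ of $S_j$ by $|z-z_0|=\tau$ is integral and satisfies
$$\M(Y)-Y(\tau\,d\vartheta)\le X/\sigma\le C\sigma .$$
Since $Y(\tau\,d\vartheta)=3\pi\tau$, also $\M(Y)\le C\sigma$.

Decompose $Y$ without cancellation into closed curves and one arc ending on the edge \cite[4.2.25]{F69}. Let the $i$th curve have length $l_i$, and put $\epsilon_i=\int(ds-\tau\,d\vartheta)\ge0$. In arclength $\dot y^2\le2(1-\tau\dot\vartheta)$, so $y$ oscillates on this curve by at most $\sqrt{2\epsilon_il_i}$. Take the cone over the curve with vertex $(z_0,y_i)$, where $y_i$ is a height attained on the curve and $y_i=0$ for the arc. The excess of this cone is at most
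$$\frac12\int\Big(\tau(1-\tau\dot\vartheta)+\frac{(y-y_i)^2}{2\tau}\Big)ds\le C\sigma\epsilon_i .$$
Using these cones in \eqref{comp} gives $\e(S_j,D_\sigma(z_0))\le CX+CE^2\sigma^2$. Hole filling yields \eqref{morrey}.

\emph{Step 4: proof of (a) and (b).} Let $z$ lie in a compact subset of $D_R\setminus\{0\}$, with $\delta=\dist(z,L)\ge E$. By Steps 2 and 3, the scale-invariant excess about $z$ at a scale comparable to $\delta$ is at most $CE^2\delta^{2\alpha-2}$, which tends to zero. By (C), $S_j$ consists there of one graph $w^j$ over $\Sigma'$, or two graphs $v_0^j\le v_1^j$ over $\Sigma$. Interior estimates for \eqref{pde} bound their gradients by $CE\delta^{\alpha-1}$.

Divided by $E$, these functions are therefore uniformly H\"older on $\{\delta\ge E\}$. A subsequence converges to $w,v_0,v_1$, in $C^1$ away from $L$. The limits solve $\Delta v=p$, and have finite energy by Step 2.

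Now let $z_j\to z_0$ on an edge, and rescale $S_j$ by $1/E$ about $(z_j,0)$. By \eqref{morrey} any limit has zero excess. Its boundary is a line at height $0$, and it projects with multiplicities $2$ and $1$. So it is a half-plane at height $0$ plus one horizontal plane. By the H\"older estimate that plane has height $w(z_0)$, and $\{v_0(z_0),v_1(z_0)\}=\{0,w(z_0)\}$. Since supports converge, (a) follows.

If $w(z_0)\ne0$, then by (a) $S_j$ misses the height $Ew(z_0)/2$ over a small disk about $z_0$. It splits there into two pieces, which converge with multiplicity one to a disk and a half-disk. So (b) follows from (C) and \eqref{pde}. The graph over the disk has gradient $O(E)$.

\emph{Step 5: excess does not concentrate on the edges.} Let $A\subset D_R\setminus\{0\}$ be compact and let $A_\delta=\{z\in A:\dist(z,L)<\delta\}$. We claim
\begin{equation}\label{noconc}
\lim_{\delta\to0}\limsup_{j\to\infty}E^{-2}\e(S_j,A_\delta)=0 .
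\end{equation}
Fix $\eta\in(0,1)$. By (a) and (b), for small $\delta$ the part of $S_j$ over $A_\delta$ with $|y|\ge\eta E$ lies on a single graph with gradient at most $C_\eta E$. It contributes at most $C_\eta\delta E^2$.

For the rest, let $\kappa(y)=\max(-\eta E,\min(y,\eta E))$. Let $\chi$ be a cutoff in $D_R\setminus\{0\}$ equal to $1$ on $A$, and put
$$\Lambda(z,y)=(z,\ y-\chi(z)\kappa(y)).$$
This map fixes the boundary, and \eqref{n} holds for it with $|b|\le C\eta E$. The part of $S_j$ over $A$ with $|y|<\eta E$ is mapped to its projection. That projection has nonnegative multiplicity. Off $A_\delta$ this is clear, since $S_j$ is a sum of graphs there. Over $A_\delta$ we have removed at most one sheet from a total multiplicity of at least one.

So $\Lambda$ removes all the excess of this part. By Step 2, it increases the remaining excess, and changes the last term of \eqref{comp}, by at most $C\eta E^2$. Hence this part has excess at most $C\eta E^2+o(E^2)$. Letting $\delta\to0$ and then $\eta\to0$ proves \eqref{noconc}.

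\emph{Step 6: proof of (c).} Let $B$ be a small disk centered on the segment, and apply $\Lambda$ with $A=\overline B$. By (a), all heights over a fixed neighborhood of $L\cap\overline B$ are less than $\eta E$. So over $B$ the current $\Lambda_\#S_j$ is the sum of the graphs of $u-\kappa(u)$ for $u=w^j,v_0^j,v_1^j$, each extended by zero up to the edge.

Fix $i\in\{0,1\}$. The graphs coming from $w^j$ and $v_i^j$ form one Lipschitz graph over $B$. Add $E\xi$ to it, where $\xi\in C_c^\infty(B)$, and use the result in \eqref{comp}. Let $U_i$ equal $w$ on $\Sigma'$ and $v_i$ on $\Sigma$. Dividing by $E^2$, and letting $j\to\infty$ and then $\eta\to0$, we get
$$0\le\int_B DU_i\cdot D\xi+\tfrac12|D\xi|^2+p\,\xi .$$
Thus $\Delta U_i=p$ in $B$ for both $i$. The harmonic function $U_1-U_0$ vanishes on half of $B$, so $v_0=v_1$ throughout. By (a), $w=0$ on both edges, and the argument applies along both. Finally, $U$ is bounded, so the singularity at $0$ is removable.

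\emph{Step 7: proof of (d).} Let $p=0$. We sum over sheets as in the definition of $|V|^2$, and put
$$H(\rho)=\int_0^{2\pi}|V(\rho,\theta)|^2d\theta,\qquad \mathcal D(\rho)=\int_{D_\rho}|DV|^2 .$$
By (b), each sheet $v$ continues harmonically across an edge wherever its value is nonzero. Test the equation with $\chi\,(|v|-\eta)_+\operatorname{sgn}v$ and let $\eta\to0$. A logarithmic cutoff removes the origin. This gives
$$\mathcal D=\rho\int V\cdot\partial_rV\,d\theta=\tfrac12\rho H' .$$

Next let $\Phi$ be a radial diffeomorphism of the plane equal to the identity outside a compact annulus in $D_R$. It preserves $L$, and $\Phi\times\mathrm{id}$ multiplies excess by a bounded factor. By \eqref{comp} and \eqref{noconc}, the energy of $V$ on the annulus is at most that of $V\circ\Phi^{-1}$. Hence
$$\int\big(\rho^2|\partial_rV|^2-|\partial_\theta V|^2\big)\,d\theta$$
is constant in $\rho$. The constant is zero, because the energy is finite. So $\rho\mathcal D'=2\rho^2\int|\partial_rV|^2d\theta$.

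By Cauchy--Schwarz, $\mathcal D/H$ is nondecreasing where $H>0$. It follows that $H>0$ everywhere and that $\log H$ is convex in $\log\rho$. The same is then true of $J(\rho)=\int_0^1H(\rho s)s\,ds$. If $J=c\rho^{2\gamma}$ on an interval, then $\mathcal D/H=\gamma$ there. Equality in Cauchy--Schwarz gives $r\partial_rV=\gamma V$ on an annulus, and hence everywhere by analyticity. $\square$

When all $t_j=0$, part (a), the height bound and the convergence of mass give
\begin{equation}\label{IJ}
I(\rho r_j)/h_j^2\to J(\rho)\qquad(0<\rho<R).
\end{equation}

\section{Regularity at a Corner}

We begin by listing the homogeneous blow-ups.

\begin{lemma}\label{homog}
Let $V\ne0$ be as in Theorem \ref{blowup}, with $p=0$, and homogeneous of degree $\gamma>0$. Then one of the following holds.
\begin{enumerate}
\item[(i)] $w=0$ on both edges, and $\gamma$ is an integer with $\gamma\ge m$.
\item[(ii)] $w$ has the same strict sign on both edges. Then $w$ and one $v_i$ form a harmonic polynomial, so $\gamma\in\Z$.
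\item[(iii)] $w$ has opposite strict signs on the edges. Then the three sheets form the function $cr^\gamma\sin\gamma\theta$ on $0\le\theta\le2\pi+\omega$, and $\gamma(2\pi+\omega)\in\pi\Z$.
\end{enumerate}
In particular $\gamma$ lies in the discrete set $\mathcal S=\Z\cup\frac{\pi}{2\pi+\omega}\Z$.
\end{lemma}

{\bf Proof:} On each edge $w$ vanishes identically or nowhere. If it vanishes on an edge, Theorem \ref{blowup}(c) gives a harmonic polynomial of degree $\gamma$ vanishing on $L$. Then $\gamma\in\Z$ and $\gamma\omega\in\pi\Z$, so $\gamma\ge m$. Otherwise we join the sheets using parts (a) and (b). In case (iii), $w$ continues into different inner sheets across the two edges, and each of these vanishes on its other edge. $\square$

\begin{lemma}\label{mean}
For $\lambda<1$ and small $r$, we have $h(\lambda r)^2\le C_\lambda(I(r)+r^{2m})$.
\end{lemma}

{\bf Proof:} On the minimal surface $M=\spt T\setminus\Gamma$ we have $\Delta_My=-\operatorname{tr}_{TM}D^2f$. If $TM$ is replaced by the tangent plane to the graph of $f$, this trace becomes $\sqrt{1+|Df|^2}\,\cM f$. The two planes differ by $O(|\nabla^My|)$. So on $\{|z|<r\}$,
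$$|\Delta_My|\le C|\nabla^My|+Cr^{m-2},\qquad\text{hence}\qquad\Delta_My^2\ge-Cr^{-2}(y^2+r^{2m}).$$
Since $y^2$ and its gradient vanish on $\Gamma$, the mean value inequality \cite[\S17]{S83} applies with no boundary term. The area ratios of $T$ near $0$ are uniformly bounded. This follows from the monotonicity formula, because radial projections of $\Gamma$ have bounded length (see \cite{EWW02}). The estimate follows. $\square$

\begin{lemma}\label{three}
Let $\gamma\in(0,m)\setminus\mathcal S$. There are $K,r_0>0$ such that, for $r<r_0$, the conditions
$$I(r)\ge Kr^{2m},\qquad I(r)\ge4^{-\gamma}I(2r)$$
imply the same conditions with $r/2$ in place of $r$.
\end{lemma}

{\bf Proof:} As $\gamma<m$, it suffices to prove the second condition. If the lemma fails, there are $r_j\to0$ with
$$I(r_j)/r_j^{2m}\to\infty,\qquad I(2r_j)\le4^\gamma I(r_j),\qquad I(r_j/2)<4^{-\gamma}I(r_j).$$
By Lemma \ref{mean}, $(r_j,0,I(r_j)^{1/2})$ is admissible in $D_2$, and $p=0$. By \eqref{IJ} the limit has $J(1)=1$, $J(2)\le4^\gamma$ and $J(1/2)\le4^{-\gamma}$. Convexity forces $J=\rho^{2\gamma}$ on $[1/2,2]$. So $V$ is homogeneous of degree $\gamma$, contradicting Lemma \ref{homog}. $\square$

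Define the order of vanishing
$$\beta=\liminf_{r\to0}\frac{\log I(r)}{2\log r}.$$
Since $h(r)=o(r)$ and \eqref{gap} holds, $1\le\beta\le\mu\le m$. The next lemma has content only at the resonant angles $\omega=\pi/m$.

\begin{lemma}\label{resonant}
$\beta<m$.
\end{lemma}

{\bf Proof:} Suppose $\beta=\mu=m$. By Lemma \ref{mean}, $h(r)=O(r^\gamma)$ for every $\gamma<m$. Put
$$G(r)=\|p_0\|r^m+\min_{t\in\R}\ \sup_{\spt T\cap\{|z|<r\}}|y-tP(z)|,$$
and let $t(r)$ attain the minimum. Then $|t(r)|\le2h(r)r^{-m}\le r^{-1/3}$ for small $r$. Also
\begin{equation}\label{tdiff}
|t(r)-t(r')|\,r^m\le2G(r')\qquad(r\le r').
\end{equation}
By \eqref{gap} and the bound on $h$, the function $g(s)=\log(e^{ms}G(e^{-s}))$ is $o(s)$ as $s\to\infty$.

Choose $s_j$ at which $g(s)-|s-\bar s_j|/j$ is within $1$ of its supremum. If the numbers $\bar s_j$ are large enough, then $s_j\to\infty$. Put $r_j=e^{-s_j}$, $t_j=t(r_j)$ and $h_j=G(r_j)$. Then
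\begin{equation}\label{temper}
G(\rho r_j)\le3\rho^m e^{|\log\rho|/j}\,h_j .
\end{equation}
Summing \eqref{tdiff} over dyadic scales gives
\begin{equation}\label{temper2}
\sup_{\spt T\cap\{|z|<\rho r_j\}}|y-t_jP|\le C(1+|\log\rho|)\rho^me^{|\log\rho|/j}\,h_j .
\end{equation}
So the sequence is admissible in $\R^2$. Let $V$ be a limit and put $d=v_1-v_0\ge0$. By \eqref{temper}, $d\le Cr^m$.

\emph{First suppose $d=0$.} Then $w=0$ on the edges, and Theorem \ref{blowup}(c) gives an entire solution $U$ of $\Delta U=p$ vanishing on $L$. By \eqref{temper2} and Liouville's theorem, $U\in\mathcal Q_m$. As $p$ is a multiple of $p_0$, Lemma \ref{center} forces $p=0$. Hence $\|p_0\|r_j^m=o(h_j)$ and $U$ is a multiple of $P$. The convergence in Theorem \ref{blowup}(a) is uniform up to $0$, by \eqref{temper2}. So $G(r_j)=o(h_j)$, which is absurd.

\emph{Now suppose $d\ne0$.} Put $F(\rho)=\rho^{-m}\int_0^\omega d(\rho,\theta)\sin m\theta\,d\theta$. This function is positive and bounded. Green's formula gives, as distributions,
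\begin{equation}\label{green}
(\rho^{2m+1}F')'=-m\rho^{m-1}\big(d(\rho,0)+d(\rho,\omega)\big)\le0 .
\end{equation}
If $F'$ were positive somewhere, $F$ would tend to $-\infty$ at $0$. So $F$ is nonincreasing and has a limit $c_0\in(0,\infty)$ at $0$.

Put $\tilde r_l=r_{j(l)}/l$ and $\tilde h_l=l^{-m}h_{j(l)}$. If $j(l)$ grows fast enough, then $(\tilde r_l,t(\tilde r_l),\tilde h_l)$ is admissible in $\R^2$, by \eqref{tdiff} and \eqref{temper}. We may also arrange that the difference $\tilde d$ of the inner sheets of its limit is a subsequential limit of $l^md(\cdot/l)$. For $\tilde d$ the function $F$ is the constant $c_0$. So $\tilde d=0$ on the edges by \eqref{green}. Parts (a) and (c) of Theorem \ref{blowup} now give $\tilde d=0$, contradicting $c_0>0$. $\square$

We return to the original current $T$, with arbitrary multiplicities.

\begin{theorem}\label{local}
Let $T$ be minimizing near $0$ with $\partial T=\cur\Gamma$, where $\Gamma$ has a corner of angle $\omega\in(0,\pi)$ at $0$. Then near $0$ one of the following holds.
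\begin{enumerate}
\item[(1)] $\spt T$ is a smooth embedded minimal surface containing $\Gamma$.
\item[(2)] $T=\cur M$, where $M$ is an embedded topological half-disk with boundary $\Gamma$, smooth away from $0$. Its unit normal has a limit at $0$. Its density at $0$ is $\Omega/2\pi$ with $\Omega\in\{\omega,\,2\pi-\omega,\,2\pi+\omega\}$, and the last value requires $\omega<2\pi/3$.
\end{enumerate}
\end{theorem}

{\bf Proof:} Suppose (1) fails. It suffices to prove (2) for $T^\circ$. Indeed, $M\setminus\Gamma$ is then connected, and $T$ has multiplicity one along the one-sided arcs. By \S3 we may assume $(k,k')=(2,1)$.

Let $r_n=2^{-n}$. We claim that
\begin{equation}\label{ratio}
I(r_n)/r_n^{2m}\to\infty,\qquad I(r_{n+1})/I(r_n)\to4^{-\beta}.
\end{equation}
For $\gamma\in(0,m)\setminus\mathcal S$ put $a_n=4^{\gamma n}I(r_n)$.

First take $\gamma>\beta$, as Lemma \ref{resonant} allows. Then $a_n$ is unbounded, so $a_n\ge\max(a_{n-1},1)$ for arbitrarily large $n$. By Lemma \ref{three}, $a_n$ is eventually nondecreasing. This gives the first limit in \eqref{ratio}, and shows that the ratio is eventually at least $4^{-\gamma}$.

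Next take $\gamma<\beta$. Then $a_n\to0$, so by Lemma \ref{three} we must have $a_n<a_{n-1}$ for all large $n$. Letting $\gamma\to\beta$ from both sides proves \eqref{ratio}.

By Lemma \ref{mean}, $(r_n,0,I(r_n)^{1/2})$ is admissible in $\R^2$, with $p=0$. Every subsequential limit has $J(2^i)=4^{\beta i}$ for all $i\in\Z$. By Theorem \ref{blowup}(d) it is homogeneous of degree $\beta$. Since $\beta<m$, Lemma \ref{homog} shows that $w$ vanishes nowhere on the edges. So Theorem \ref{blowup}(b) applies along both edges. As this holds for every subsequence, the normal of $M=\spt T$ tends to $e_3$ at $0$, uniformly up to the boundary.

Thus $|z|$ has no critical points on $M\setminus\{0\}$, or on its boundary, near $0$. So $M$ is topologically a cone over a level set of $|z|$. On this level set $\theta$ is strictly increasing, with total variation $2\pi+\omega$. It is therefore either an arc of angle $2\pi+\omega$, or an arc of angle $\omega$ together with a circle. These correspond to cases (iii) and (ii) of Lemma \ref{homog}.

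\emph{Case (ii) is impossible.} Here $S_n$ is the sum of a graph over a full disk and a graph over $\Sigma$. Say the first converges, after division by $E$, to the harmonic polynomial $U$ formed by $w$ and $v_0$; the other case is symmetric. The function $v_1-U$ is positive and homogeneous of positive degree in $\Sigma$. So $v_1-U-1$ changes sign in some disk $B\Subset\Sigma$. Then $\max(v_1,U+1)$ is not harmonic in $B$, and a perturbation $\xi\in C_c^\infty(B)$ lowers its Dirichlet integral by some $c>0$.

Choose a compactly supported $\chi$, equal to $1$ on a disk containing $B$ and $0$, with $\int|D\chi|^2<c$. Note that $\int DU\cdot D\chi=0$. Raise the full graph in $S_n$ by $E\chi$. Over $B$, rewrite the two sheets as their maximum and minimum, and add $E\xi$ to the maximum. For large $n$ this lowers the excess by a fixed multiple of $E^2$, contradicting \eqref{comp}.

\emph{Case (iii) requires $\omega<2\pi/3$.} Write $\beta(2\pi+\omega)=i\pi$. The difference of the inner sheets is a multiple of $r^\beta\cos\beta(\theta+\pi)$ for $0\le\theta\le\omega$. It is positive on the edges, and hence in $\Sigma$. At $\theta=\omega/2$ the cosine is $\cos(i\pi/2)$. So $i$ is even and $\beta\omega<\pi$. Since $\beta\ge1$ we have $i>2$, so $i\ge4$. Hence $4\omega<2\pi+\omega$. $\square$

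\begin{theorem}\label{global}
Let $\Gamma\subset\R^3$ be a finite disjoint union of oriented piecewise smooth Jordan curves without cusps, and let $T$ be a minimizing integral current with $\partial T=\cur\Gamma$. Then $\spt T$ is a compact embedded topological surface, whose boundary is a union of components of $\Gamma$. In particular it has finite genus. If $\Gamma$ is connected, then $\spt T$ is connected with boundary $\Gamma$, and $T$ has multiplicity one.
\end{theorem}

{\bf Proof:} The support is compact by the convex hull property. Theorem \ref{local} applies at the corners, and (R) applies at all other points, since $\Gamma$ is $C^{1,1}$ there. So $\spt T$ is a compact surface, and its boundary is open and closed in $\Gamma$. Each component has nonempty boundary, because $\R^3$ contains no closed minimal surface. The last assertion follows. $\square$

\section{Infinite Genus at a Cusp}

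A cusp contributes $\pi$ to the total curvature.

\begin{theorem}\label{cusp}
For each $\epsilon>0$ there is a Jordan curve $\Gamma$ of total curvature less than $4\pi+\epsilon$ with the following properties. It consists of one $C^\infty$ regular arc whose two ends meet in a cusp. For every minimizing $T$ with $\partial T=\cur\Gamma$, the surface $\spt T\setminus\Gamma$ has infinite genus.
\end{theorem}

{\bf Proof:} Put $\sigma_n=2^{-n-1}$, $\tau_n=\frac34\sigma_n$ and $s_n=\frac54\sigma_n$, so that $\sigma_{n+1}<s_{n+1}<\tau_n$. We use parametrized closed curves which begin and end at the point $s=0$ of the two strands
$$s\mapsto(s,\pm b(s),a(s)),\qquad0\le s\le1 .$$
The strands are traversed in opposite directions, so they cancel as currents where $b=0$.

To obtain $\Gamma_0$, cut a thin notch into $D_2$ along the positive $x_1$-axis and round its mouth. We take $a_0=0$, and $b_0\ge0$ positive exactly on $(\sigma_0,1]$. The total curvature can be made less than $4\pi+\epsilon/2$: the circle contributes about $2\pi$, the mouth about $\pi$, and the cusp $\pi$. Let $\Gamma^*$ denote a short arc of the curve around $(-2,0,0)$. We shall change only $a$, $b$ and $\Gamma^*$.

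\emph{The induction.} We construct curves $\Gamma_n$ such that:
\begin{enumerate}
\item[(A)] $b_n\ge0$ is positive exactly on $(\sigma_n,1]$.
\item[(B)] There is a thin open rectangle $O_n$ with $[-2,\tau_n]\times\{0\}\subset O_n\subset\{x_1<\sigma_n\}$ over which all minimizers for $\cur{\Gamma_n}$ equal the same multiplicity one graph. This graph, of a smooth function $w_n$, is bounded by $\Gamma^*$. Moreover $a_n(s)=w_n(s,0)$ on $[0,\tau_n]$.
\end{enumerate}
These hold for $n=0$, since the planar region is the only minimizer. Given $\Gamma_n$, we make four changes, each as small in $C^\infty$ as we wish. When curves converge in $C^1$, their minimizers subconverge to minimizers, because the least mass is continuous.

First, change $a$ near $s_{n+1}$ so that $a-w_n(\cdot,0)$ has a transversal zero there. This does not alter the current $\cur{\Gamma_n}$. Fix a very small circle about $(s_{n+1},0)$. By (B) and (C), all curves in some $C^1$ neighborhood of the new one have the following property.
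\begin{enumerate}
\item[$(*_{n+1})$] Every minimizer contains a smooth closed curve $c_{n+1}$, disjoint from the boundary, which is a graph over that circle and has length less than $10^{-3}\sigma_{n+1}$. The strand $(s,b,a)$ crosses the cylinder over the circle exactly twice, once above $c_{n+1}$ and once below it.
\end{enumerate}
We keep all later curves, and their limit, in this neighborhood.

Second, fix $O_{n+1}\Subset O_n\cap\{x_1<\sigma_{n+1}\}$, and add a small nonnegative bump to $b$ so that (A) holds for $n+1$. By (C), every minimizer is now a graph over $O_{n+1}$. It is close to $w_n$ in $C^1$, and in $C^\infty$ away from $\Gamma^*$.

Third, we make this graph unique by a standard trimming argument (compare \cite{M78}). Choose one minimizer $T'$. Push part of $\Gamma^*$ slightly into its graph, cutting off a lens $Z$. Let $T$ be any minimizer for the new curve. Then $\M(T)\le\M(T')-\M(\cur Z)$. So $T+\cur Z$ is a minimizer for the old curve, and there is no cancellation in the sum. Its graph over $O_{n+1}$ contains $Z$, and so equals that of $T'$ by analyticity. This defines $w_{n+1}$.

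Fourth, add to $a$ the function $(w_{n+1}-w_n)(\cdot,0)$, multiplied by a fixed cutoff equal to $1$ on $[0,\tau_{n+1}]$ and supported over $O_{n+1}$. This does not alter the current, and it gives (B).

We make the changes so small that $\Gamma_n$ converges in $C^\infty$ to a curve $\Gamma$ of total curvature less than $4\pi+\epsilon$. The limit $b$ is positive on $(0,1]$ and vanishes to infinite order at $0$. So $\Gamma$ is a Jordan curve with one cusp $q$, and it satisfies $(*_n)$ for all $n\ge1$.

\emph{The genus.} Let $T$ be a minimizer for $\Gamma$ and let $M=\spt T\setminus\Gamma$. The arc $\Gamma\setminus\{q\}$ is one-sided. Otherwise, as in Lemma \ref{multone}, $\spt T$ would be a closed minimal surface.

Fix $n$. Suppose that a component $N$ of $M\setminus(c_1\cup\dots\cup c_n)$ has closure disjoint from $\Gamma\setminus\{q\}$. Then $\cur N$ is minimizing, and its boundary is a nonzero signed sum of some of the curves $c_1,\ldots,c_n$. Let $i$ be the least index that occurs. The isoperimetric inequality gives $\M(\cur N)\le10^{-6}\sigma_i^2$. By monotonicity, $N$ lies within $10^{-3}\sigma_i$ of $\spt\partial\cur N$. The curves with larger index are at distance at least $\sigma_i/2$ from $c_i$. As $N$ is connected, $\partial\cur N=\pm\cur{c_i}$.

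So $\overline N$ lies in the convex hull of $c_i$, and meets the cylinder over the $i$th circle only in $c_i$. Take the piece of the strand inside that cylinder, and extend it by two vertical rays pointing away from $c_i$. By $(*_i)$ the resulting line links $c_i$ once. Hence the strand meets $\overline N$, a contradiction.

Every component of $M\setminus(c_1\cup\dots\cup c_n)$ therefore accumulates on $\Gamma\setminus\{q\}$. This arc has a connected collar in $M$ which misses $c_1,\ldots,c_n$. So these $n$ disjoint closed curves do not separate $M$, and $M$ has genus at least $n$. $\square$

\appendix
\section{Appendix}

The following substitute for the Hopf lemma was used in \S3.

\begin{lemma}\label{hopf}
Let $u_1<u_2$ solve the minimal surface equation near the vertex of each closed subsector of $\{|\theta|<\Omega/2\}$. Suppose $|Du_i|+r|D^2u_i|\to0$ as $r\to0$ on each such subsector. Then for every $\gamma>\pi/\Omega$ we have $u_2-u_1\ge cr^\gamma$ near the vertex of each closed subsector, with $c>0$.
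\end{lemma}

{\bf Proof:} The difference $d=u_2-u_1$ solves $\mathcal Ld=a_{ij}D_{ij}d+b_iD_id=0$, where $a_{ij}\to\delta_{ij}$ and $r|b|\to0$. Choose $\lambda\in(\pi/\Omega,\gamma)$ so that the given subsector lies in $\{|\theta|<\pi/2\lambda\}$. On this sector put
$$\zeta=r^\gamma(\cos\lambda\theta+\delta\cos^2\lambda\theta).$$
For small $\delta>0$,
$$\Delta\zeta=r^{\gamma-2}\big((\gamma^2-\lambda^2)\cos\lambda\theta+2\delta\lambda^2+\delta(\gamma^2-4\lambda^2)\cos^2\lambda\theta\big)\ge2\delta\lambda^2r^{\gamma-2}.$$
So $\mathcal L\zeta>0$ for $r\le r_0$, if $r_0$ is small. The function $\zeta$ vanishes on the sides and at the vertex, and $d\ge c\zeta$ on $r=r_0$ for some $c>0$. The maximum principle gives $d\ge c\zeta$. $\square$

\end{document}
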